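\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,enumitem,hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{corollary}[theo]{Corollary}
\newtheorem{proposition}[theo]{Proposition}
\newtheorem*{conj*}{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Kn}{\mathcal{K}^n}
\newcommand{\Ln}{\mathcal{L}^n}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\lin}{lin}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\relint}{relint}

\begin{document}

\title[From packing minima to successive minima]{Lattice points in convex bodies: from packing minima to successive minima}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Henk, Schymura and Xue bounded the number of lattice points in a convex body $K$ in terms of its packing minima. We pass from the packing minima to the larger successive minima $\lambda_i$ of $K-K$ and prove
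\[
\#(K\cap\Lambda)\le\prod_{i=1}^n\Big(\frac1{\lambda_i}+1\Big)
\]
in every dimension, with equality exactly for lattice boxes. This is the conjecture of Betke, Henk \& Wills (1993) without its floor brackets.

We deduce an inequality that contains both this bound and the one for packing minima, and we show that the conjecture itself holds up to the factor $(4/3)^n$.
\end{abstract}

\maketitle

\section{Introduction}

We write $\Kn$ for the family of \emph{convex bodies} in $\R^n$, that is, of compact convex sets with interior points, and $\Ln$ for the family of \emph{lattices} of rank $n$ in $\R^n$. The \emph{difference body} $K_c=K-K$ of $K\in\Kn$ is the unit ball of a norm $\|\cdot\|_{K_c}$. Its \emph{successive minima} with respect to $\Lambda\in\Ln$ are
\[
\lambda_i=\lambda_i(K_c,\Lambda)=\min\{\lambda>0:\dim(\lambda K_c\cap\Lambda)\ge i\},\qquad 1\le i\le n,
\]
where the dimension of a set is that of its affine hull. Minkowski's 2nd Theorem gives the volume bound $\vol(K)/\det(\Lambda)\le\prod_{i=1}^n1/\lambda_i$ (cf.~\cite[Sect.~23]{Gruber}).

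For the number of lattice points, a residue class argument of Betke, Henk \& Wills \cite[Thm.~2.1]{BHW} yields
\begin{equation}\label{eq:first}
\#(K\cap\Lambda)\le\left\lfloor\frac1{\lambda_1}+1\right\rfloor^n .
\end{equation}
They proposed the following refinement for origin-symmetric bodies, and Malikiosis later dropped the symmetry assumption.

\begin{conj*}[\cite{BHW,Mal}]
For all $K\in\Kn$ and $\Lambda\in\Ln$,
\begin{equation}\label{eq:BHW}
\#(K\cap\Lambda)\le\prod_{i=1}^n\left\lfloor\frac1{\lambda_i}+1\right\rfloor .
\end{equation}
\end{conj*}

The conjecture is known for $n\le3$ \cite{BHW,Mal} (see also \cite{Xue}) and for ellipsoids \cite{MalEll}. In general dimension it has been approached by weakening the right-hand side in three ways.

First, one may replace the successive minima by smaller parameters. A \emph{lattice plane} is a linear subspace $L$ spanned by points of $\Lambda$, and $\cdot|L^\perp$ denotes the orthogonal projection along $L$. Henk, Schymura \& Xue \cite{HSX} introduced the \emph{packing minima}
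\[
\rho_j=\max\{\lambda_1(K_c|L^\perp,\Lambda|L^\perp): L\text{ a lattice plane},\ \dim L=n-j\},
\]
which are studied further in \cite{HHX}. Put $\bar\rho_j=\max\{\rho_j,\dots,\rho_n\}$. Then $\rho_j\le\bar\rho_j\le\lambda_{n-j+1}$ by \cite[Prop.~1.1]{HSX}. The main theorem of that paper, together with its refinement \cite[Thms.~1.3 \& 4.6]{HSX}, reads
\begin{equation}\label{eq:HSX}
\#(K\cap\Lambda)\le\prod_{j=1}^n\left\lfloor\frac1{\bar\rho_j}+1\right\rfloor\le\prod_{j=1}^n\left\lfloor\frac1{\rho_j}+1\right\rfloor .
\end{equation}

Second, one may allow a factor depending on $n$. Henk \cite{Henk} obtained $2^{n-1}$ for origin-symmetric bodies. Malikiosis \cite{Mal} obtained $(4/e)\sqrt3^{\,n-1}$ in general and $(4/e)(40/9)^{(n-1)/3}$ in the symmetric case.

Third, one may give up the floor brackets and enlarge the summand $1$. Freyer \& Lucas \cite{FL} proved the bound $\prod_{i=1}^n(1/\lambda_i+n)$. Very recently, Wang \& Xue \cite{WX} improved it to
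\begin{equation}\label{eq:WX}
\#(K\cap\Lambda)\le\prod_{i=1}^n\Big(\frac1{\lambda_i}+i\Big),
\end{equation}
as a consequence of a sharp inequality that also involves the volume. Tointon \cite{Toi} showed that
\begin{equation}\label{eq:Toi}
\#(K\cap\Lambda)\le\prod_{i=1}^k\Big(\frac1{\mu_i}+\frac{\mu_k}{\mu_i}\Big)
\end{equation}
whenever $0<\mu_1\le\dots\le\mu_k$ and $\mu_i\le\lambda_i$. Here $k$ counts the minima $\lambda_i\le1$, or only those with $\lambda_i\le1/2$ if $K=-K$. The inequality with summand $1$ in every factor was considered by Bey, Henk, Henze \& Linke \cite{BHHL}, who verified it for special classes of lattice polytopes.

Our main result is that this last inequality always holds. By a \emph{lattice box} we mean a set $z+\sum_{i=1}^n[0,m_i]\,b_i$, where $z\in\Lambda$, the $b_i$ form a basis of $\Lambda$, and the $m_i$ are positive integers.

\begin{theo}\label{thm:main}
Let $K\in\Kn$ and $\Lambda\in\Ln$. Then
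\[
\#(K\cap\Lambda)\le\prod_{i=1}^n\left(\frac1{\lambda_i(K_c,\Lambda)}+1\right),
\]
and equality holds if and only if $K$ is a lattice box.
\end{theo}

Only the first $\dim(K\cap\Lambda)$ factors are needed (Corollary~\ref{cor:planes}). Hence Theorem~\ref{thm:main} implies \eqref{eq:WX}, and it implies \eqref{eq:Toi} for every choice of the $\mu_i$. Applied to large dilates of $K$, it recovers Minkowski's volume bound, which the proof does not use. It also settles \eqref{eq:BHW} whenever the numbers $1/\lambda_i$ are integers. We do not prove \eqref{eq:BHW} in general: each of our factors exceeds the conjectured one by the fractional part of $1/\lambda_i$.

Because of these fractional parts, \eqref{eq:HSX} can still be smaller than the bound in Theorem~\ref{thm:main}. The two estimates, however, are the extreme members of one family.

\begin{theo}\label{thm:mixed}
Let $K\in\Kn$ and $\Lambda\in\Ln$. Then, for every $0\le k\le n$,
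\[
\#(K\cap\Lambda)\le\prod_{i=1}^k\Big(\frac1{\lambda_i}+1\Big)\cdot\prod_{j=1}^{n-k}\left\lfloor\frac1{\bar\rho_j}+1\right\rfloor .
\]
\end{theo}

The case $k=0$ is \eqref{eq:HSX}, so the minimum over $k$ is never worse than the bound of \cite{HSX}. It can be better by a factor of order $n^{(1/2-o(1))n}$ (Proposition~\ref{prop:example}).

Finally, we return to the factor by which \eqref{eq:BHW} is known. The best exponential rates we are aware of come from \eqref{eq:Toi}. The choice $\mu_i=\min\{\lambda_i,1/2\}$ gives $(3/2)^n$, and for $K=-K$ the choice $\mu_i=\min\{\lambda_i,1/3\}$ gives $(4/3)^n$. We lower both.

\begin{theo}\label{thm:factor}
Let $K\in\Kn$ and $\Lambda\in\Ln$. Then
\[
\#(K\cap\Lambda)\le\Big(\frac43\Big)^n\prod_{i=1}^n\left\lfloor\frac1{\lambda_i}+1\right\rfloor .
\]
If $K$ is origin-symmetric, then $4/3$ may be replaced by $9/7$.
\end{theo}

Two ingredients of the proof of Theorem~\ref{thm:main} are classical. One is the comparison of volumes in $(K\cap\Lambda)+tK\subseteq(1+t)K$, which also underlies \cite{Toi}. The other is Minkowski's slicing along the flag of the successive minima (cf.~\cite{Henk}). The new step is to move from the scale $\lambda_k$ to the scale $\lambda_{k+1}$ by the Brunn--Minkowski inequality for non-convex sets. This costs nothing once the theorem is known for $k$-dimensional sections.

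Section~\ref{sec:volume} carries out this induction. In Section~\ref{sec:main} we deduce Theorem~\ref{thm:main} and determine its equality cases. Section~\ref{sec:floors} brings in residue classes and contains the proofs of Theorems~\ref{thm:mixed} and~\ref{thm:factor}. The last section constructs lattices whose packing minima are far below their successive minima.

\section{Volume inequalities for sums of sections}\label{sec:volume}

We fix $K\in\Kn$ and $\Lambda\in\Ln$, and we set $\lambda_0=0$ and
\[
N_k=\prod_{i=1}^k\Big(\frac1{\lambda_i}+1\Big),\qquad 0\le k\le n .
\]
Choose linearly independent $v_1,\dots,v_n\in\Lambda$ with $\|v_i\|_{K_c}=\lambda_i$, and let $L_k=\lin\{v_1,\dots,v_k\}$, with $L_0=\{0\}$. By the definition of the successive minima,
\begin{equation}\label{eq:flag}
\|z\|_{K_c}\ge\lambda_k\qquad\text{for all }z\in\Lambda\setminus L_{k-1},\quad 1\le k\le n .
\end{equation}
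We write $\vol_k$ for the $k$-dimensional volume, where $\vol_0$ of a point is $1$.

We call $(A,M)$ a \emph{$k$-pair} if, for some $x,y\in\R^n$,
\[
A=K\cap\Lambda\cap(x+L_k)\ne\emptyset,\qquad M=K\cap(y+L_k),\qquad\dim M=k .
\]
The induction depends on allowing $A$ and $M$ to lie in different translates of $L_k$. We first reduce the volume of $A+tM$ to pairs of lower dimension.

\begin{lemma}\label{lem:slicing}
Let $(A,M)$ be a $k$-pair, let $0\le j<k$, and let $0<t\le\lambda_{j+1}$. For $u,v\in L_j^\perp$, write $A_u=A\cap(u+L_j)$ and $M_v=M\cap(v+L_j)$. Then
\[
\vol_k(A+tM)=t^{k-j}\sum_{u\in A|L_j^\perp}\ \int_{M|L_j^\perp}\vol_j(A_u+tM_v)\,dv .
\]
Moreover, $(A_u,M_v)$ is a $j$-pair for all $u\in A|L_j^\perp$ and $v\in\relint(M|L_j^\perp)$.
\end{lemma}

\begin{proof}
The sets $A_u+t\relint M$ are pairwise disjoint. Indeed, suppose that $a+tx=a'+tx'$ with $a,a'\in A$ and $x,x'\in\relint M$. Then $(1+\delta)(x'-x)\in M-M\subseteq K_c$ for some $\delta>0$, and so $\|a-a'\|_{K_c}<t\le\lambda_{j+1}$. By \eqref{eq:flag}, we get $a-a'\in L_j$, that is, $a$ and $a'$ belong to the same $A_u$.

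Since the relative boundary of $M$ is a null set, it follows that
\[
\vol_k(A+tM)=\sum_u\vol_k(A_u+tM).
\]
The intersection of $A_u+tM$ with the plane $u+tv+L_j$ is $A_u+tM_v$. Fubini's theorem and the substitution $v\mapsto u+tv$ now give the formula. The last assertion holds because $M_v=K\cap(v+L_j)$ meets $\relint M$ for the stated $v$.
\end{proof}

We use the Brunn--Minkowski inequality in the following form (see \cite[Thm.~8.1.1]{BZ}). If $X,Y\subseteq\R^k$ are compact sets of positive volume, not necessarily convex, then
\begin{equation}\label{eq:BM}
\vol_k(X+Y)^{1/k}\ge\vol_k(X)^{1/k}+\vol_k(Y)^{1/k},
\end{equation}
and equality holds only if $X$ and $Y$ are homothetic convex bodies.

\begin{proposition}\label{prop:key}
Let $0\le k\le n$ and let $(A,M)$ be a $k$-pair.
\begin{enumerate}[label=\roman*)]
\item We have $\#A\le N_k$.
\item For every $t\ge\lambda_k$,
\[
\vol_k(A+tM)\ge\frac{\#A}{N_k}\,(1+t)^k\vol_k(M).
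\]
\item If $k\ge1$ and equality holds in ii) for some $t>\lambda_k$, then $\#A=N_k$ and $\conv A$ is a translate of $M$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use induction on $k$. For $k=0$, both $A$ and $M$ are points and there is nothing to prove. So let $k\ge1$.

We begin with ii) for $t=\lambda_k$. Apply Lemma~\ref{lem:slicing} with $j=k-1$. As $\lambda_k\ge\lambda_{k-1}$, the induction hypothesis applies to the pairs $(A_u,M_v)$ and yields
\begin{equation}\label{eq:base}
\begin{split}
\vol_k(A+\lambda_kM)&\ge\lambda_k\sum_u\frac{\#A_u}{N_{k-1}}(1+\lambda_k)^{k-1}\int\vol_{k-1}(M_v)\,dv\\
&=\frac{\#A}{N_k}(1+\lambda_k)^k\vol_k(M).
\end{split}
\end{equation}
In the last step we used $N_k=N_{k-1}(1+\lambda_k)/\lambda_k$. Note that \eqref{eq:base} is now established for all $k$-pairs.

For i), we pair $A$ with a section that almost contains it. Choose $a\in A$ and $p\in\inte K$. For $0<\varepsilon<1$, let
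\[
M_\varepsilon=K\cap\big((1-\varepsilon)a+\varepsilon p+L_k\big).
\]
This section contains an interior point of $K$, so $(A,M_\varepsilon)$ is a $k$-pair. Moreover, $(1-\varepsilon)A+\varepsilon p\subseteq M_\varepsilon$. Hence $A+\lambda_kM_\varepsilon$ lies in a translate of $\big((1-\varepsilon)^{-1}+\lambda_k\big)M_\varepsilon$, and \eqref{eq:base} gives
\[
\frac{\#A}{N_k}(1+\lambda_k)^k\le\Big(\frac1{1-\varepsilon}+\lambda_k\Big)^k .
\]
Letting $\varepsilon\to0$ proves i).

Now let $t>\lambda_k$ and put $\theta=(\#A/N_k)^{1/k}$, so that $\theta\le1$ by i). The convexity of $M$ gives $A+tM=(A+\lambda_kM)+(t-\lambda_k)M$. Using \eqref{eq:BM}, then \eqref{eq:base}, and then $\theta\le1$, we obtain
\begin{align*}
\vol_k(A+tM)^{1/k}&\ge\vol_k(A+\lambda_kM)^{1/k}+(t-\lambda_k)\vol_k(M)^{1/k}\\
&\ge\big(\theta(1+\lambda_k)+t-\lambda_k\big)\vol_k(M)^{1/k}\\
&\ge\theta(1+t)\vol_k(M)^{1/k}.
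\end{align*}
This completes the proof of ii).

Under the assumption of iii), all three inequalities are tight. The third gives $\theta=1$. The first two then show that $A+\lambda_kM$ is a translate of $(1+\lambda_k)M$. Taking convex hulls, we see that $\conv A+\lambda_kM$ is a translate of $M+\lambda_kM$. A comparison of support functions cancels the summand $\lambda_kM$.
\end{proof}

\section{A discrete Minkowski-type inequality for successive minima}\label{sec:main}

The inequality in Theorem~\ref{thm:main} is Proposition~\ref{prop:key}~i) for $k=n$. Before turning to equality, we record a version for arbitrary sections.

\begin{corollary}\label{cor:planes}
For every affine subspace $E\subseteq\R^n$ of dimension $d$, we have $\#(K\cap\Lambda\cap E)\le N_d$.
\end{corollary}

\begin{proof}
Let $A=K\cap\Lambda\cap E$. We may assume that $\#A\ge2$ and, after a lattice translation, that $0\in A$. Then $P=\conv A$ is a convex body in the lattice plane $\lin A$, whose dimension $d'$ is at most $d$. Since $P_c\subseteq K_c$, we have $\lambda_i(P_c,\Lambda\cap\lin A)\ge\lambda_i$ for $i\le d'$. The inequality of Theorem~\ref{thm:main}, applied to $P$, gives $\#A\le N_{d'}\le N_d$.
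\end{proof}

Suppose now that $A=K\cap\Lambda$ has exactly $N_n$ elements. By Proposition~\ref{prop:key}~ii), the compact subset $A+\lambda_nK$ of the convex body $(1+\lambda_n)K$ has full volume. Therefore
\begin{equation}\label{eq:fill}
A+\lambda_nK=(1+\lambda_n)K\qquad\text{and}\qquad K=\conv A,
\end{equation}
where the second identity follows from the first by taking convex hulls.

We first treat the case of equal minima. Tilings of a convex body by homothetic copies of itself were studied by Groemer \cite{Groemer}, and the lattice structure allows a short direct argument here.

\begin{lemma}\label{lem:cube}
If $\lambda_1=\dots=\lambda_n$ and $\#(K\cap\Lambda)=N_n$, then $K$ is a lattice box.
\end{lemma}

\begin{proof}
By \eqref{eq:first}, the number $q=1/\lambda_1+1\ge2$ is an integer. Let $T=\lambda_1K$. The translates $z+T$, $z\in\Lambda$, have pairwise disjoint interiors, and \eqref{eq:fill} says that $A+T=qT$. By iteration, each $q^jT$, $j\ge1$, is a finite union of lattice translates of $T$. Thus $\Lambda+T$ contains arbitrarily large balls, so that $\Lambda+T=\R^n$ and $\vol(T)\ge\det(\Lambda)$. All of this remains true when $K$ is moved by a lattice vector.

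By \eqref{eq:fill}, $K$ is a lattice polytope. Let $F$ be one of its facets, and move a vertex of $F$ to the origin. Let $\eta$ be the linear form with $\eta(\Lambda)=\Z$ that vanishes on $F$ and is non-negative on $K$. We claim that $\eta\le1$ on $T$.

Assume otherwise, and take $z\in\Lambda$ with $\eta(z)=-1$. Then $\inte(z+T)$ contains a point $x$ of the hyperplane $H=\{\eta=0\}$. The lattice $\Lambda\cap H$ has rank $n-1$, and the facets $q^jT\cap H$ contain arbitrarily large balls of $H$. After adding a vector of $\Lambda\cap H$ to $z$ and $x$, we may therefore assume that $x\in q^jT$ for some $j$. Then $z+T$ overlaps one of the lattice translates that make up $q^jT$, and so it coincides with that translate. This is impossible, since $z\in z+T$ and $\eta\ge0$ on $q^jT$.

Finally, put a vertex of $K$ at the origin and choose $n$ facets through it whose forms $\eta_1,\dots,\eta_n$ are linearly independent. By the claim, $T$ lies in the parallelepiped $\{0\le\eta_i\le1,\ 1\le i\le n\}$. Its volume is $\det(\Lambda)/m$, where $m$ is the index of $(\eta_1,\dots,\eta_n)(\Lambda)$ in $\Z^n$. Hence $m=1$ and $T$ equals this parallelepiped. So $T=\sum_i[0,1]\,b_i$ for a basis $b_1,\dots,b_n$ of $\Lambda$, and $K=(q-1)T$.
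\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
It remains to characterize equality. A lattice box with $m_1\ge\dots\ge m_n$ has $\lambda_i=1/m_i$ and contains $\prod_i(m_i+1)$ lattice points, so it attains the bound.

For the converse, we use induction on $n$. Let $A=K\cap\Lambda$ satisfy $\#A=N_n$. Put $t=\lambda_n$, and let $k$ be the number of indices $i$ with $\lambda_i<t$. Lemma~\ref{lem:cube} settles the case $k=0$, which includes $n=1$. So let $1\le k<n$ and $L=L_k$, and note that $N_n=N_k(1/t+1)^{n-k}$. We slice parallel to $L$. By \eqref{eq:fill}, Lemma~\ref{lem:slicing} and Proposition~\ref{prop:key}~ii),
\begin{align*}
(1+t)^n\vol(K)&=t^{n-k}\sum_{u\in A|L^\perp}\int_{K|L^\perp}\vol_k(A_u+tK_v)\,dv\\
&\ge t^{n-k}\,\frac{\#A}{N_k}(1+t)^k\vol(K)=(1+t)^n\vol(K).
\end{align*}
Thus the pair $(A_u,K_v)$ attains equality in Proposition~\ref{prop:key}~ii) for every $u$ and almost every $v$. Since $t>\lambda_k$, part iii) applies. It shows that every $A_u$ has $N_k$ elements, and that all the sets $\conv A_u$ and almost all sections $K_v$ are translates of one another.

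After a lattice translation, we may assume that $0\in A$ and that $0$ is a vertex of $P=\conv(A\cap L)$. The polytope $P$ has dimension $k$ and contains $N_k$ lattice points. Its successive minima are at least $\lambda_1,\dots,\lambda_k$, because $P_c\subseteq K_c$. So $P$ attains equality in dimension $k$, and by induction it is a lattice box for $\Lambda\cap L$.

The sections $K_v$ depend continuously on $v\in\relint(K|L^\perp)$. Hence $K_v=P+y(v)$ for all such $v$, with a unique $y(v)\in v+L$. For $0\le s\le1$, the convexity of $K$ gives
\[
P+(1-s)y(v)+sy(v')\subseteq P+y\big((1-s)v+sv'\big).
\]
A compact set contains no translate of itself by a non-zero vector, so $y$ is affine. We extend it affinely to $L^\perp$. Taking closures, we find that $K=P+Q$ with $Q=y(K|L^\perp)$.

For $u\in A|L^\perp$, the translate $\conv A_u$ of $P$ lies in $K_u=P+y(u)$ and so equals it. In particular, its vertex $y(u)$ is a lattice point, and $y(0)=0$. Since $K=\conv A$, the set $Q$ is the convex hull of these points $y(u)$, and their number is $N_n/N_k=(1/t+1)^{n-k}$. Therefore $E=\lin Q$ is a lattice plane complementary to $L$. By \eqref{eq:flag}, every non-zero $z\in\Lambda\cap E$ satisfies $\|z\|_{Q_c}\ge\|z\|_{K_c}\ge t$. So $Q$ attains equality in dimension $n-k$, and by induction it is a lattice box for $\Lambda\cap E$.

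Consequently, $K=P+Q$ is a lattice box for $\Lambda'=(\Lambda\cap L)\oplus(\Lambda\cap E)$. In particular, $K$ meets every coset of $\Lambda'$. On the other hand, $A_u=y(u)+(P\cap\Lambda)\subseteq\Lambda'$ for all $u$, that is, $K\cap\Lambda\subseteq\Lambda'$. Hence $\Lambda'=\Lambda$.
\end{proof}

\begin{rem}
The proof of Proposition~\ref{prop:key} uses the lattice only through \eqref{eq:flag}. The bound $N_n$ therefore holds for every finite subset of $K$ whose differences satisfy \eqref{eq:flag}, for any flag of subspaces and any numbers $0<\lambda_1\le\dots\le\lambda_n$. In this generality, floor brackets cannot be inserted. The five vertices of a regular pentagon with unit sides lie in a disc of diameter $\delta<2$, and $\lfloor\delta+1\rfloor^2=4$. A proof of \eqref{eq:BHW} would thus have to use more of the lattice than these separation conditions.
\end{rem}

\section{Bounds involving residue classes}\label{sec:floors}

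We now combine Theorem~\ref{thm:main} with the counting of residue classes. The first proof adapts the projection argument of \cite[Sect.~4]{HSX}, with Corollary~\ref{cor:planes} controlling the innermost sections.

\begin{proof}[Proof of Theorem~\ref{thm:mixed}]
Let $p_i=\lfloor1/\bar\rho_{n-i+1}+1\rfloor$ for $1\le i\le n$, so that $p_1\ge\dots\ge p_n$. We have to show that
\[
\#(K\cap\Lambda)\le B_k:=N_k\,p_{k+1}\cdots p_n .
\]

For a positive integer $p$, call a lattice plane $L$ \emph{$p$-good} if
\[
\big(\tfrac1pK_c+L\big)\cap\Lambda\subseteq L .
\]
The space $\R^n$ is $p$-good, and so is the intersection of two $p$-good planes. Hence there is a smallest $p_i$-good plane $E_i$. A $p$-good plane is $p'$-good for all $p'\ge p$, and thus
\[
E_1\subseteq\dots\subseteq E_n\subseteq E_{n+1}:=\R^n .
\]
Write $d_i=\dim E_i$. We have $\bar\rho_{n-i+1}=\rho_j$ for some $j\ge n-i+1$, and $\rho_j>1/p_i$. A plane attaining $\rho_j$ is therefore $p_i$-good, and its dimension is $n-j\le i-1$. This shows that $d_i\le i-1$ for all $i$.

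Consider $a,a'\in K\cap\Lambda$ with $a-a'\in p_i(\Lambda\cap E_{i+1})+(\Lambda\cap E_i)$, say $a-a'=p_iz+w$. Then $z\in\frac1{p_i}K_c+E_i$, so $z\in E_i$ and $a-a'\in E_i$. The sublattice in question has index $p_i^{d_{i+1}-d_i}$ in $\Lambda\cap E_{i+1}$. Hence the points of $K\cap\Lambda$ in one translate of $E_{i+1}$ occupy at most $p_i^{d_{i+1}-d_i}$ translates of $E_i$. With Corollary~\ref{cor:planes}, we get
\begin{equation}\label{eq:blocks}
\#(K\cap\Lambda)\le N_{d_{k+1}}\prod_{i=k+1}^np_i^{\,d_{i+1}-d_i},\qquad 0\le k<n .
\end{equation}

We finish by downward induction on $k$, the case $k=n$ being Theorem~\ref{thm:main}. Let $k<n$. If $p_{k+1}\ge1/\lambda_{k+1}+1$, then $B_k\ge B_{k+1}$ and we are done.

Otherwise, we compare \eqref{eq:blocks} with $B_k$ factor by factor. The first $d_{k+1}\le k$ factors agree. For $i\ge k+1$, each position $l$ with $d_i<l\le d_{i+1}$ carries the factor $p_i$ in \eqref{eq:blocks}. If $l>k$, then $p_i\le p_l$, because $l\le d_{i+1}\le i$. If $l\le k$, then
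\[
p_i\le p_{k+1}<1/\lambda_{k+1}+1\le1/\lambda_l+1 .
\]
So the right-hand side of \eqref{eq:blocks} is at most $B_k$.
\end{proof}

The next lemma is due to Henk \cite{Henk}; see also \cite{Mal}. We include its short proof.

\begin{lemma}\label{lem:chain}
Let $m_1,\dots,m_n$ be integers such that $m_i>1/\lambda_i$ for all $i$ and $m_{i+1}$ divides $m_i$ for $i<n$. Then $\#(K\cap\Lambda)\le m_1\cdots m_n$.
\end{lemma}

\begin{proof}
Choose a basis $b_1,\dots,b_n$ of $\Lambda$ with $L_i=\lin\{b_1,\dots,b_i\}$ for all $i$. Let $\Gamma$ be the sublattice generated by $m_1b_1,\dots,m_nb_n$. Suppose that $z\in\Gamma\cap K_c$ is non-zero, say $z\in L_i\setminus L_{i-1}$. Then $z/m_i\in\Lambda\setminus L_{i-1}$ has norm at most $1/m_i<\lambda_i$, contradicting \eqref{eq:flag}. Hence the points of $K\cap\Lambda$ are pairwise incongruent modulo $\Gamma$.
\end{proof}

Compared with \eqref{eq:BHW}, Theorem~\ref{thm:main} loses most when $1/\lambda_i$ is small, whereas rounding up to a chain of divisors can be arranged to lose least there. We exploit this by taking a geometric mean of the two bounds.

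\begin{proof}[Proof of Theorem~\ref{thm:factor}]
Let $G=\#(K\cap\Lambda)$ and $q_i=\lfloor1/\lambda_i+1\rfloor$. As in Corollary~\ref{cor:planes}, we may pass to the affine hull of $K\cap\Lambda$. This preserves origin-symmetry and does not increase the claimed bounds. So we assume that $\dim(K\cap\Lambda)=n$. Then $\lambda_n\le1$, and so $q_i\ge2$ for all $i$.

Let $m_i$ be the least power of $2$ with $m_i\ge q_i$. Then $m_i\le2(q_i-1)$. Theorem~\ref{thm:main} and Lemma~\ref{lem:chain} give
\[
G^3\le\prod_{i=1}^n(q_i+1)^2m_i\le\prod_{i=1}^nq_i^3\cdot2\Big(1+\frac1{q_i}\Big)^2\Big(1-\frac1{q_i}\Big).
\]
On $[0,1]$, the function $2(1+x)^2(1-x)$ takes its maximum $64/27=(4/3)^3$ at $x=1/3$. This proves the first claim.

If $K=-K$, then $K_c=2K$, so $\lambda_n\le1/2$ and $q_i\ge3$. Now let $m_i$ be the least number of the form $3\cdot2^j$, $j\ge0$, with $m_i\ge q_i$. As before,
\[
G^7\le\prod_{i=1}^nq_i^7\,c_i,\qquad\text{where }c_i=\Big(1+\frac1{q_i}\Big)^6\frac{m_i}{q_i}.
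\]
If $q_i=3$, then $c_i=(4/3)^6<5.8$. If $q_i\ge4$, then $m_i\le2(q_i-1)$. Since $2(1+x)^6(1-x)$ is increasing on $[0,1/4]$, we get $c_i\le\frac32(5/4)^6<5.8$. The second claim follows from $5.8<(9/7)^7$.
\end{proof}

\section{Lattices with small packing minima}\label{sec:example}

For boxes, the packing minima coincide with the successive minima in reverse order \cite[Sect.~1]{HSX}, so the gain over \eqref{eq:HSX} is not visible there. We close with examples in which it is superexponential in the dimension. They come from a standard averaging argument of Minkowski--Hlawka type.

\begin{proposition}\label{prop:example}
For every even dimension $n=2k$, there are an origin-symmetric $K\in\Kn$ and a lattice $\Lambda\in\Ln$ such that
\[
\prod_{i=1}^n\Big(\frac1{\lambda_i}+1\Big)\le\big(45(k+1)\big)^k
\qquad\text{and}\qquad
\prod_{j=1}^n\left\lfloor\frac1{\bar\rho_j}+1\right\rfloor\ge\Big(\frac k2\Big)^{2k}.
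\]
\end{proposition}

\begin{proof}
Let $K=\{x\in\R^n:\|x\|_1\le k/2\}$, so that $\|x\|_{K_c}=\|x\|_1/k$. For a matrix $W\in[0,1]^{k\times k}$, let
\[
\Lambda=\{(x+Wy,\,2y):x,y\in\Z^k\}.
\]

Choose $W$ uniformly at random. For fixed $y\in\Z^k\setminus\{0\}$, the point $Wy$ is uniformly distributed modulo $\Z^k$. The probability that it lies within $\ell_1$-distance $k/44$ of $\Z^k$ is therefore at most
\[
\frac{(2k/44)^k}{k!}\le\Big(\frac e{22}\Big)^k .
\]
There are at most $2^k\binom{2k}k\le8^k$ vectors $y\in\Z^k$ with $\|y\|_1\le k$. Since $8e<22$, we can fix $W$ such that none of the corresponding events occurs.

Then every lattice vector with $y\ne0$ has $\ell_1$-norm greater than $k/44$, and every non-zero lattice vector has $\ell_1$-norm at least $1$. Hence $\lambda_i\ge1/k$ for $i\le k$ and $\lambda_i\ge1/44$ for $i>k$. This gives the first inequality.

For the second, let $L\ne\R^n$ be a lattice plane, and let $e_1,\dots,e_n$ be the unit vectors. If $e_i\notin L$ for some $i\le k$, then $e_i|L^\perp$ is a non-zero point of $\Lambda|L^\perp$ in $\frac1kK_c|L^\perp$. Otherwise, $L$ contains $\R^k\times\{0\}$, and $e_{k+i}\notin L$ for some $i\le k$. In this case $2e_{k+i}\in\frac2kK_c$ has the same non-zero projection as the lattice vector with $x=0$ and $y=e_i$. Thus $\rho_j\le2/k$ for every $j$, and each factor $\lfloor1/\bar\rho_j+1\rfloor$ exceeds $k/2$.
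\end{proof}

For these bodies and lattices, the sharper of the two bounds in \eqref{eq:HSX} is at least $(n/720)^{n/2}$ times the bound of Theorem~\ref{thm:main}.

\end{document}
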